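\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\SDP{\operatorname{SDP}}
\def\ba{{\bf a}}
\def\bc{{\bf c}}
\def\be{{\bf e}}
\def\bg{{\bf g}}
\def\bh{{\bf h}}
\def\bn{{\bf n}}
\def\bu{{\bf u}}
\def\bx{{\bf x}}
\def\by{{\bf y}}
\def\bz{{\bf z}}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}

\begin{document}

\title{Matrix optimization below the spectral edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the probability that the maximum over the unit sphere of a random
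quadratic form, with or without a Gaussian external field, falls below the
value set by the edge of the semicircle law. This is a large deviation at
speed $n^2$. We compute its exact rate, on an interval below the edge, for
every Wigner matrix whose entries have a finite fourth moment and a
non-negative characteristic function. This covers quadratic forms with i.i.d.\
coefficients of an arbitrary symmetric law with four moments, and in
particular the spherical Sherrington--Kirkpatrick model with i.i.d.\ $\pm1$
couplings. The rate is explicit and is not universal. The proof rests on a
central limit theorem for inner products of sub-Gaussian vectors, which needs
neither independent coordinates nor a functional inequality.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be an $n$-by-$n$ Wigner matrix whose spectrum asymptotically fills
$[-2,2]$, and let $\bh$ be an independent vector of i.i.d.\ $N(0,\Gamma/n)$
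variables, $\Gamma\ge0$. This paper is about unusually small values of
\begin{equation}\label{eq:F}
F_n^{W,\bh}:=\sup_{\bx\in S^{n-1}}\Big(\frac12\bx^TW\bx+\bh^T\bx\Big),
\end{equation}
which is minus the ground state energy of the spherical
Sherrington--Kirkpatrick model in a random field.

The large deviations of \eqref{eq:F} at speed $n$ were studied by the replica
method in \cite{FLD}. Dembo and Zeitouni \cite{DZ} proved the Large Deviation
Principle (LDP), both conditionally on a general Wigner matrix and averaged
over the Gaussian Orthogonal Ensemble (GOE). Their rate functions are infinite
at every $m<1$. Indeed, $F_n^{W,\bh}\ge\frac12\lambda_1(W)$, where $\lambda_1$
is the top eigenvalue, so reaching such $m$ requires moving a positive fraction
of the spectrum. In \cite{LFD} the point $m=1$ is called the wall. The change
of speed at such a wall for mixed spherical models with Gaussian couplings is
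proved in \cite{HS}.

For the GOE, the cost of crossing the wall is computed from the joint density
of the eigenvalues, see \cite{BG,BDG,DM}. Other entry laws have no such
density. The upper tail of $\lambda_1$, at speed $n$, can still be treated
with spherical integrals \cite{GH,CDG}. For the lower tail, concentration of
measure \cite{GZ} gives bounds of the form $e^{-cn^2}$, and \cite{EX} treats
small deviations on the Tracy--Widom scale. We refer to \cite{Gu} and the
introduction of \cite{Ha} for surveys. We are not aware of an exact evaluation
of the lower tail at speed $n^2$ for any discrete entry law.

Here we carry out such an evaluation for a class of laws defined by a
positivity condition, with no assumption on smoothness or on the decay of tails
beyond the fourth moment. In the rest of the introduction we state the results,
describe the rate function and comment on the proof.

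\subsection{LDP below the edge}

Throughout, $W$ is symmetric, $W_{ii}=0$, and $W_{ij}=\xi_{ij}/\sqrt n$ for
$i<j$, where the $\xi_{ij}$ are independent copies of a variable $\xi$ of law
$P$.

\begin{assumption}\label{ass}
$\E\xi^2=1$, $m_4:=\E\xi^4<\infty$, and $\hat P(\omega):=\E e^{i\omega\xi}\ge0$
for all $\omega\in\R$. In particular, $P$ is symmetric.
\end{assumption}

\begin{remark}\label{rem:ex}
Let $J_{ij}$, $i\ne j$, be i.i.d.\ with {\em any} symmetric law of variance one
and finite fourth moment. Then
\[
\frac1{\sqrt{2n}}\sum_{i\ne j}J_{ij}x_ix_j=\frac12\bx^TW\bx
\qquad\text{for}\qquad \xi_{ij}=\frac{J_{ij}+J_{ji}}{\sqrt2}\,,
\]
and $\hat P$ is the square of a real function, so Assumption \ref{ass} holds.
Subject to the moment conditions, it also holds for the difference of two
independent Wigner matrices with a common law (such as two adjacency matrices
of $G(n,q)$), for symmetric laws with an atom of mass at least $\frac12$ at
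zero, and for scale mixtures of Gaussians.
\end{remark}

The rate function is given in parametric form. For $\alpha\ge0$ set
\[
\Lambda(\alpha):=\log\E e^{-\alpha\xi^2},\qquad s(\alpha):=-\Lambda'(\alpha).
\]
For small $u\ge0$ let $\alpha_u$ be the solution near zero of
$\alpha s(\alpha)=4u^2(1-u)$. With $s_u:=s(\alpha_u)$ and
$\Delta_u:=1+2u-4u^2$, define
\begin{align}
b(u)&:=2(1-u)\sqrt{s_u/\Delta_u}\,,\qquad
p(u):=4u^2\sqrt{\Delta_u/s_u}\,,\label{eq:bp}\\
I(b(u))&:=\frac14\log\Delta_u-\frac u2+\frac{3u^2}2
-\frac12\big(\alpha_us_u+\Lambda(\alpha_u)\big).\label{eq:I}
\end{align}
By Proposition \ref{prop:rf} below, this defines $I$ on a left neighborhood of
$2$. Our theorem also covers the quantity
\[
\SDP(W):=\min\{n^{-1}\Tr D:\ D\text{ diagonal},\ D\succeq W\}\le\lambda_1(W),
\]
which by duality is the value of the semidefinite relaxation of
$n^{-1}\max_{\bx\in\{\pm1\}^n}\bx^TW\bx$.

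\begin{theorem}\label{thm:main}
Under Assumption \ref{ass} there is $b_0=b_0(P)<2$ such that for every
$b\in(b_0,2)$,
\[
\lim_{n\to\infty}\frac1{n^2}\log\P\big(\lambda_1(W)\le b\big)
=\lim_{n\to\infty}\frac1{n^2}\log\P\big(\SDP(W)\le b\big)=-I(b).
\]
\end{theorem}

As $I$ is continuous, the theorem is unaffected by adding to $W$ a diagonal of
norm $o(1)$. For the problem \eqref{eq:F} it gives the following.

\begin{corollary}\label{cor:F}
Under Assumption \ref{ass}, for any $\Gamma\ge0$ and $m\in(b_0/2,1)$,
\[
\lim_{\delta\to0}\lim_{n\to\infty}\frac1{n^2}\log\P\big(|F_n^{W,\bh}-m|<\delta\big)
=\lim_{n\to\infty}\frac1{n^2}\log\P\big(F_n^{W,\bh}\le m\big)=-I(2m).
\]
\end{corollary}

\subsection{The rate function}

\begin{proposition}\label{prop:rf}
For small $u$, the function $b(u)$ decreases strictly from $2$, the function
$p(u)$ increases strictly from $0$, and $I'(b(u))=-p(u)/2$. In particular, $I$
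is strictly decreasing and strictly convex to the left of $2$, with $I(2)=0$.
Further, as $\delta\downarrow0$,
\begin{equation}\label{eq:exp}
I(2-\delta)=\frac{\delta^3}{24}+\frac{15-4m_4}{256}\,\delta^4+o(\delta^4).
\end{equation}
\end{proposition}

The leading term in \eqref{eq:exp} is that of the Tracy--Widom left tail, while
the next one already depends on $P$. The last term of \eqref{eq:I} is half the
Cram\'er cost of lowering the empirical second moment of the entries to $s_u$.
The other three terms do not involve $P$. They can be read as the cost, in
logarithmic energy, of confining a measure of mean zero and variance one to a
half-line.

\begin{remark}
For $J_{ij}=\pm1$ in Remark \ref{rem:ex}, we have
$\Lambda(\alpha)=\log\frac{1+e^{-2\alpha}}2$. Thus, for $b\in(b_0,2)$, the
number of $n$-by-$n$ sign matrices $J$ with $\bx^TJ\bx\le b\sqrt{n/2}$ for all
$\bx\in S^{n-1}$ is $2^{n^2}e^{-n^2I(b)+o(n^2)}$, with this $\Lambda$ in
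\eqref{eq:I}.
\end{remark}

\begin{remark}
Two cases remain open here. We make no claim for $b\le b_0$. Also, a
{\em symmetric} matrix with $\pm1$ entries has $\hat P=\cos$, and is not
covered by Assumption \ref{ass}.
\end{remark}

We end the introduction with the plan of the proof. The constraint
$W\preceq b$ is replaced by a free diagonal matrix $D\succ W$, at a price $p$
per unit of trace. With $M=D-W$, the conditional law of one row $\bx$ given the
complementary minor $M'$ is then exactly
\begin{equation}\label{eq:rowintro}
\text{const}\cdot e^{-\frac p2\bx^T(M')^{-1}\bx}\prod_jP(dx_j).
\end{equation}
The row thus plays the role of the external field in \cite{DZ}, in the regime
where the Lagrange multiplier sticks to the top of the spectrum. The matrix
$(M')^{-1}$ has arbitrarily large eigenvalues. For discrete $P$ this makes
\eqref{eq:rowintro} a spin system at arbitrarily low temperature in some
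directions, so no Poincar\'e inequality is at hand. We use three steps instead.
\begin{enumerate}
\item Since $\hat P\ge0$, the law \eqref{eq:rowintro} is sub-Gaussian for
{\em every} $M'$. For Gaussian measures on lattices this argument is classical
\cite{Ba}.
\item The inner product of two independent symmetric sub-Gaussian vectors is
asymptotically a scale mixture of Gaussians (Proposition \ref{prop:clt}).
Related limit theorems are known for uniformly random directions \cite{DF} and
for log-concave vectors \cite{JLV}. Our proof shows that the error in Stein's
identity takes only $e^{o(n)}$ essentially different values, in the spirit of
the low complexity gradients of \cite{CD,El}.
\item Applied to two rows, this gives an equation for the covariance of a row,
of the adaptive TAP type \cite{OW}. For small $p$ the equation is a
contraction, and it determines the spectrum of $M$. The a priori bound that
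starts the contraction is propagated by adding one row at a time, as in
\cite{ASS}.
\end{enumerate}

\section{Proofs}

We write $\tr=n^{-1}\Tr$ and $\|A\|_2=(\tr A^TA)^{1/2}$. Further, $\|A\|$ is
the operator norm and $\mu_A$ the empirical spectral measure. We use the
following three known results.
\begin{itemize}
\item $\|W\|\to2$ in probability \cite{BY}.
\item A centered Gaussian vector satisfies
$\P(\max_j|g_j|\le1)\ge\prod_j\P(|g_j|\le1)$ \cite{Si}.
\item A convex $T$-Lipschitz function $f\ge0$ of independent uniform signs
satisfies $\P(f\le(\E f^2)^{1/2}-r)\le Ce^{-r^2/(CT^2)}$ for all $r>0$, with
$C$ universal \cite{Ta}.
\end{itemize}

\subsection{Rate function: regularity properties}

\begin{proof}[Proof of Proposition \ref{prop:rf}]
The function $s$ is non-increasing and $C^1$ on $[0,\infty)$, with $s(0)=1$ and
$s'(0)=1-m_4$. Hence $\alpha_u=4u^2+o(u^2)$ is $C^1$ and increasing for small
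$u$, and $p(u)$ is strictly increasing. Differentiation gives
\[
d\log b=\frac{ds_u}{2s_u}-\frac{2-3u}{(1-u)\Delta_u}\,du,\qquad
dI=\frac{4u^2(2-3u)}{\Delta_u}\,du-\frac{\alpha_u}2\,ds_u .
\]
So $b(u)$ is strictly decreasing. Since $pb=8u^2(1-u)=2\alpha_us_u$, we get
$dI=-\frac p2\,db$. Finally, $\delta=2-b(u)=4u-(13-4m_4)u^2+o(u^2)$ and
\[
\frac{p(u)}2=2u^2+2u^3+o(u^3)=\frac{\delta^2}8+\frac{15-4m_4}{64}\,\delta^3+o(\delta^3).
\]
Integrating in $\delta$ yields \eqref{eq:exp}.
\end{proof}

\subsection{An auxiliary CLT for inner products}\label{sec:clt}

Call a random vector $\ba\in\R^N$ {\em $L$-sub-Gaussian} if
$\E e^{\la\bz,\ba\ra}\le e^{L|\bz|^2/2}$ for all $\bz$. Then
$\E\la\bz,\ba\ra^2\le L|\bz|^2$. Consequently, for a complex random variable
$\phi$ and an orthogonal projection $\Pi$ of rank $r$,
\begin{equation}\label{eq:subg}
|\E[\phi\,\ba]|^2\le L\,\E|\phi|^2,\qquad \E e^{|\Pi\ba|^2/(4L)}\le2^{r/2}.
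\end{equation}
(For the second bound, average the definition over a Gaussian $\bz$.) In this
subsection $L$ is fixed, $N\to\infty$, and $\ba$ is $L$-sub-Gaussian with the
same law as $-\ba$. All estimates are uniform over such laws.

Quadratic forms in $\ba$ need not concentrate. The next lemma, proved by the
energy increment argument of \cite{FK}, shows that they do so on each cell of a
small partition.

\begin{lemma}\label{lem:cells}
There is a partition of $\R^N$ into at most $\sqrt N$ symmetric cells, and a
matrix valued function $\Sigma(\cdot)$, constant on cells, such that
$0\preceq\Sigma\preceq2L$ and
\begin{equation}\label{eq:pure}
\sup_A\E\big|\ba^TA(\ba)\ba-\Tr A(\ba)\Sigma(\ba)\big|=o(N).
\end{equation}
The supremum is over symmetric $A(\cdot)$, constant on cells, with
$\|A(\cdot)\|\le1$.
\end{lemma}

\begin{proof}
For a partition with at most $\sqrt N$ cells, let $\Sigma^0$ be the conditional
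mean of $\ba\ba^T$ given the cell. On a cell of probability $q>0$, let $\Pi$ be
the spectral projection of $\Sigma^0$ on $(2L,\infty)$, and $r$ its rank. By
\eqref{eq:subg} and Jensen's inequality,
\[
2Lr\le\Tr\Pi\Sigma^0\le2Lr\log2+4L\log(1/q).
\]
Hence $\Tr\Pi\Sigma^0\le14L\log(1/q)$. Put $\Sigma=(I-\Pi)\Sigma^0$. Both
$q\log(1/q)$ and $q\log^2(1/q)$ are at most one, so for large $N$,
\begin{equation}\label{eq:energy}
\E\Tr(\Sigma^0-\Sigma)\le14L\sqrt N,\qquad\E\Tr[(\Sigma^0)^2]\le5L^2N.
\end{equation}
Start from the trivial partition, and let $\eps^2=20L^2/\log_2N$. If some $A$
has $\E|\ba^TA\ba-\Tr A\Sigma^0|>\eps N$, split each cell according to the sign
of this even function. The new conditional mean $\Sigma^1$ satisfies
$\E|\Tr A(\Sigma^1-\Sigma^0)|>\eps N$. So $\E\Tr[(\Sigma^0)^2]$ increases by
$\E\Tr[(\Sigma^1-\Sigma^0)^2]\ge\eps^2N$. By \eqref{eq:energy} the process
stops within $\frac14\log_2N$ steps, and then \eqref{eq:pure} holds.
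\end{proof}

Restricting the construction to rational $A$, we may take the partition to
depend measurably on the law of $\ba$.

\begin{proposition}\label{prop:clt}
Let $\theta\in\R^N$ be $(L/N)$-sub-Gaussian and independent of $\ba$. Set
$\eta=\la\ba,\theta\ra$ and $v=\theta^T\Sigma(\ba)\theta$. Then for each
$\omega\in\R$,
\begin{align}
\E_\theta\sup_w\big|\E_\ba\big[w(\ba)\big(e^{i\omega\eta}-e^{-\omega^2v/2}\big)\big]\big|&\to0,
\label{eq:clt1}\\
\E_\theta\sup_w\big|\E_\ba\big[w(\ba)\big(e^{i\omega\eta}\ba
-i\omega e^{-\omega^2v/2}\Sigma(\ba)\theta\big)\big]\big|&\to0,\label{eq:clt2}
\end{align}
where the suprema are over $w:\R^N\to[-1,1]$ that are constant on cells.
\end{proposition}

\begin{proof}
Call a uniformly bounded sequence of subsets of normed spaces {\em thin} if,
for each $\eps>0$, it has $\eps$-nets of size $e^{o(N)}$. The functions $w$ of
the statement form a thin class in $L^2(\ba)$. The maximal inequality for
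sub-Gaussian variables and the bound $\E|\theta|^2\le L$ give
\begin{equation}\label{eq:max}
\E\sup_{\by\in\mathcal Y}|\la\by,\theta\ra|\to0\qquad
\text{for any thin }\mathcal Y\subset\mathbb C^N .
\end{equation}
By \eqref{eq:subg} we may work on the event $|\theta|^2\le2L$. For any bounded
measurable $w$, define the error in Stein's identity,
\[
R_w(\bz):=\E\big[w(\ba)\big(i\ba+\Sigma(\ba)\bz\big)e^{i\la\ba,\bz\ra}\big].
\]
By \eqref{eq:subg}, $|R_w(\bz)|\le C_L(1+|\bz|)(\E w^2)^{1/2}$.

\noindent{\bf I.} {\em For fixed $r$, the set $\{R_w(\bz):|\bz|\le r\}$ is
thin, uniformly over all $|w|\le1$.} Fix $S>0$. Let $\bg\sim N(0,\frac SNI)$
and $\tilde w=we^{S\Tr\Sigma/(2N)}$, so that $|\tilde w|\le e^{SL}$. Gaussian
integration gives
\[
\E_\bg R_{\tilde w}(\bz+\bg)=\E\Big[w\,e^{S(\Tr\Sigma-|\ba|^2)/(2N)}
\Big(i\ba+\Sigma\bz+\frac{iS}N\Sigma\ba\Big)e^{i\la\ba,\bz\ra}\Big].
\]
The first exponential is bounded, and tends to one in probability by
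\eqref{eq:pure}. In view of \eqref{eq:subg}, the right side is $R_w(\bz)+o(1)$
in norm. Next, the Jacobian of $R_{\tilde w}$ at $\bz$ is
\[
\E\big[\tilde we^{i\la\ba,\bz\ra}(\Sigma-\ba\ba^T)\big]
+i\,\E\big[\tilde we^{i\la\ba,\bz\ra}\Sigma\bz\,\ba^T\big].
\]
The real and imaginary parts of the first matrix have bounded operator norm,
and trace norm $o(N)$ by \eqref{eq:pure}. Its squared Hilbert--Schmidt norm is
thus $o(N)$, uniformly in $\bz$. That of the second matrix is $O(|\bz|^2)$, by
\eqref{eq:subg} applied to each row. The Gaussian Poincar\'e inequality now
yields
\begin{equation}\label{eq:stable}
\sup_{|w|\le1,\,|\bz|\le r}\E_\bg|R_{\tilde w}(\bz+\bg)-R_w(\bz)|^2\to0 .
\end{equation}
Suppose that $|\bz_k|\le r$ and that the values $R_w(\bz_k)$ are more than
$\eps$ apart. The sets $E_k=\{\bz:|R_{\tilde w}(\bz)-R_w(\bz_k)|\le\eps/2\}$
are disjoint. By \eqref{eq:stable}, $\P(\bz_k+\bg\in E_k)\ge\frac12$ for large
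$N$. Changing measure and using Cauchy--Schwarz,
$\P(\bg\in E_k)\ge\frac14e^{-Nr^2/S}$. So there are at most $4e^{Nr^2/S}$ such
points. As $S$ is arbitrary, the claim follows.

\noindent{\bf II.} {\em The limit \eqref{eq:clt1} holds with the supremum over
any class $\mathcal W$ of functions $|w|\le1$ that is thin in $L^2(\ba)$.} Let
$\mathcal W'$ consist of the products of elements of $\mathcal W$ with
$[-1,1]$-valued functions that are constant on cells. This class is thin. By
Step {\bf I} and the Lipschitz dependence of $R_w$ on $w$, so is
\[
\mathcal Y=\{R_{w'}(\bz):w'\in\mathcal W',\ |\bz|\le|\omega|\sqrt{2L}\}.
\]
Given $\theta$, the variable $v$ is constant on cells. For $y$ between $0$ and
$\omega$ we therefore have $w'=we^{-(\omega^2-y^2)v/2}\in\mathcal W'$, and
\[
\frac d{dy}\E_\ba\big[we^{-(\omega^2-y^2)v/2}e^{iy\eta}\big]
=\la R_{w'}(y\theta),\theta\ra .
\]
Integrate over $y$ and apply \eqref{eq:max}.

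\noindent{\bf III.} {\em Proof of \eqref{eq:clt2}.} Let $w$ range over the
functions in the statement. By Step {\bf II}, the real and imaginary parts of
all the vectors $R_w(\omega\theta)$ lie in a non-random thin set $\mathcal U$.
Thus $|R_w(\omega\theta)|^2\le2\sup_{\bu\in\mathcal U}|\la\bu,R_w(\omega\theta)\ra|$,
where
\[
\la\bu,R_w(\omega\theta)\ra=i\,\E_\ba[w\la\bu,\ba\ra e^{i\omega\eta}]
+\omega\,\E_\ba[w\la\Sigma\bu,\theta\ra e^{i\omega\eta}].
\]
The vectors $\Sigma\bu$, over all cells and all $\bu\in\mathcal U$, form a thin
set. So the second term is uniformly small by \eqref{eq:max}. In the first
term, clip $\la\bu,\ba\ra$ to $[-T,T]$, at a cost $O(1/T)$. The clipped
functions $w\la\bu,\ba\ra$ form a thin class of odd functions, while $v$ is
even in $\ba$. By Step {\bf II} their contribution is uniformly small. Hence
$\E_\theta\sup_w|R_w(\omega\theta)|\to0$. This is \eqref{eq:clt2} with
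$e^{i\omega\eta}$ in place of $e^{-\omega^2v/2}$. To exchange the two, test
against an arbitrary unit vector $\bu$ and apply \eqref{eq:clt1} with the
bounded weight $w\la\bu,\Sigma\theta\ra$, which is constant on cells.
\end{proof}

Suppose that $\Psi$ has a Fourier transform bounded by $Ce^{-\omega^2/C}$, and
let $\varphi_v$ be the $N(0,v)$ law. Integrating Proposition \ref{prop:clt}
over $\omega$ gives, uniformly in such $\Psi$ and in $w$,
\begin{equation}\label{eq:cltPsi}
\begin{aligned}
\E_\ba[w\Psi(\eta)]&=\E_\ba[w\,(\Psi*\varphi_v)(0)]+o(1),\\
\E_\ba[w\Psi(\eta)\ba]&=\E_\ba[w\,(\Psi*\varphi_v)'(0)\,\Sigma\theta]+o(1),
\end{aligned}
\end{equation}
with errors whose norms tend to zero in $L^1(\theta)$.

\subsection{A tilted ensemble}

Fix $p>0$ and $t\in(0,1)$. Let $D$ range over the diagonal matrices, with
Lebesgue measure $dD$, and put $M=D-W$. Define
\[
Z_n(p,t):=\E\int{\bf 1}_{\{M\succ0\}}(\det M)^{ptn/2}e^{-pn\Tr M/2}\,dD,
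\]
and let $Q=Q_{n,p,t}$ be the law of $M$ under the normalized integrand. It is
invariant under permutations of the indices. The parameter $t$ is a
regularization, and eventually tends to zero.

Suppose $D_0\succeq W$ and $\tr D_0\le b$. Integrating only over
$D-D_0\in[\eps,2\eps]^n$ shows that for $\eps\in(0,1)$,
\begin{equation}\label{eq:Zlow}
Z_n\ge\P(\SDP(W)\le b)\,\eps^n\exp\Big(-\frac{pn^2}2\big(b+2\eps+t\log\tfrac1\eps\big)\Big).
\end{equation}
On the other hand, $\det M\le\prod_iD_{ii}\le e^{\Tr D}$. So for every $W$,
every $b\ge0$ and large $n$,
\begin{equation}\label{eq:Zup}
\int{\bf 1}_{\{M\succ0,\ \tr M\ge b\}}(\det M)^{ptn/2}e^{-pn\Tr M/2}\,dD
\le\exp\Big(-\frac{pn^2}2(1-t)b+bn\Big).
\end{equation}
Since $\|W\|\to2$, these bounds show that for each $\rho>0$ there is
$t_0(\rho)>0$ such that, for all $p>0$, $t\le t_0(\rho)$ and large $n$,
\begin{equation}\label{eq:global}
e^{-2pn^2}\le Z_n\le1,\qquad Q(\tr M>2+\rho)\to0 .
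\end{equation}

For a positive definite matrix $A$ and a vector $\bx$ of i.i.d.\ entries of law
$P$, set
\[
\zeta(A):=\E e^{-\frac p2\bx^TA^{-1}\bx},
\]
and let $q_A$ be the law of $\bx$ tilted by this exponential. Let $M'$ be the
minor of $M$ without the first row and column. Put
$\bx=\sqrt n(M_{1j})_{j\ge2}$, $\ba=(M')^{-1/2}\bx$ and $\tau=1/(M^{-1})_{11}$.
Then
\begin{equation}\label{eq:schur}
M_{11}=\tau+|\ba|^2/n,\qquad\det M=\tau\det M' .
\end{equation}
Hence, under $Q$ and given $M'$, the variables $\bx$ and $\tau$ are
independent, $\bx$ has law $q_{M'}$, and $\tau$ has the Gamma density
proportional to $\tau^{ptn/2}e^{-pn\tau/2}$. In particular $\tau\to t$ in
probability, and
\begin{equation}\label{eq:trG}
\E_Q\tr M^{-1}=\E_Q[1/\tau]=1/t .
\end{equation}
The next lemma is the only place where we use $\hat P\ge0$ rather than just the
symmetry of $P$.

\begin{lemma}\label{lem:pos}
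For any $A\succ0$, the vector $A^{-1/2}\bx$ is symmetric and
$(1/p)$-sub-Gaussian under $q_A$. Further,
$\log\zeta(A)\ge-\frac32\Tr\log(I+2pA^{-1})$.
\end{lemma}

\begin{proof}
Let $\bg\sim N(0,pA^{-1})$. For any $\by$,
\[
\E e^{-\frac p2(\bx-\by)^TA^{-1}(\bx-\by)}
=\E\Big[e^{-i\la\bg,\by\ra}\prod_j\hat P(g_j)\Big]
\le\E\prod_j\hat P(g_j)=\zeta(A).
\]
Taking $\by=A^{1/2}\bz/p$ and expanding the square gives the first claim. Next,
$\hat P(g)\ge e^{-g^2}{\bf 1}_{\{|g|\le1\}}$. Therefore
\[
\zeta(A)\ge\det(I+2pA^{-1})^{-1/2}\,\P(\max_j|g_j'|\le1),\qquad
\bg'\sim N\big(0,p(A+2p)^{-1}\big).
\]
Each $g'_j$ has variance at most $\frac12$. By the inequalities of
\v{S}id\'ak and Chebyshev, the last probability is at least
$\exp(-2p\Tr(A+2p)^{-1})$. Conclude using $y/(1+y)\le\log(1+y)$.
\end{proof}

By \eqref{eq:schur} and Lemma \ref{lem:pos}, $\E_QM_{11}^2$ is bounded
uniformly in large $n$, in $t\le1$, and in $p$ bounded away from zero.

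\subsection{Cavity identities}\label{sec:cav}

From here through Proposition \ref{prop:limit}, the parameters $(p,t)$ are
fixed, or form a sequence in $n$ with a limit in $(0,\infty)\times(0,1)$.
Constants $C$ depend only on $P$. The terms $O(1)$, $o(1)$ and $o_Q(1)$ (the
last meaning convergence to zero in $Q$-probability) may depend on $p,t$, but
are uniform in the index $j$ below. We write w.h.p.\ for ``with $Q$-probability
tending to one''.

Fix $j\ge2$, and let $M''$ be the minor of $M$ without the indices $1$ and $j$.
Let $\bx^\circ,\by\in\R^{n-2}$ be the rows $1$ and $j$ of $\sqrt nM$ without
these two coordinates. Put
\[
\ba^\circ=(M'')^{-1/2}\bx^\circ,\quad\bc=(M'')^{-1/2}\by,\quad
\theta=\bc/\sqrt n,\quad\eta=\la\ba^\circ,\theta\ra,
\]
as well as $\tau'=1/((M')^{-1})_{jj}$ and $\sigma^2=\tau'/p$. Schur's formula
for $M'$ gives
\[
|\ba|^2=|\ba^\circ|^2+\frac{(x_j-\eta)^2}{\tau'},\qquad
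g_j:=p\big((M')^{-1}\bx\big)_j=\frac{x_j-\eta}{\sigma^2}.
\]
Given $M''$, let $Q_0$ be the law under which $\bx^\circ,\by\sim q_{M''}$,
$x_j\sim P$ and $\tau,\tau'$, with the above Gamma law, are all independent.
Applying \eqref{eq:schur} twice,
\begin{equation}\label{eq:dens}
\frac{dQ(\,\cdot\,|M'')}{dQ_0}=\frac1{\mathcal Z}\,e^{-(x_j-\eta)^2/(2\sigma^2)},
\qquad\mathcal Z\ge\exp\Big(-\frac p{2t}(1+p^{-2})\Big).
\end{equation}
The bound on $\mathcal Z$ is Jensen's inequality, since
$\E_{Q_0}\eta^2\le p^{-2}$ by Lemma \ref{lem:pos}. The density \eqref{eq:dens}
is thus bounded. In particular, whatever tends to zero in probability under
$Q_0$ does so under $Q$. Also, $x_j$, $g_j$ and $\la\bu,\ba\ra$, for bounded
$M'$-measurable $\bu$, are bounded in $L^4(Q)$.

Let $\iota:\R^{n-2}\to\R^{n-1}$ insert a zero at coordinate $j$, and set
\[
U=(M')^{1/2}\iota\,(M'')^{-1/2},\qquad\bn=\sqrt{\tau'}\,(M')^{-1/2}\be_j .
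\]
These are $M'$-measurable, the matrix $(U,\bn)$ is orthogonal, and
\begin{equation}\label{eq:U}
U^T\ba=\ba^\circ,\qquad\la\bn,\ba\ra=\sqrt{\tau'}\,g_j/p,\qquad
U^TM'U=M''+\theta\theta^T .
\end{equation}

Apply Lemma \ref{lem:cells}, with $L=1/p$, to the common law of $\ba^\circ$ and
$\bc$ under $Q_0$. The resulting cells and $\Sigma(\cdot)$ depend only on
$M''$. Define the {\em cavity variance} $V_j:=t/p+v$, where
$v=\theta^T\Sigma(\ba^\circ)\theta$. By \eqref{eq:pure},
\begin{equation}\label{eq:v}
v=\tr\Sigma(\ba^\circ)\Sigma(\bc)+o_Q(1)
=n^{-1}(\ba^\circ)^T\Sigma(\bc)\,\ba^\circ+o_Q(1).
\end{equation}
For $V>0$ let
\[
\bar s(V):=s\Big(\frac1{2V}\Big),\qquad\kappa(V):=\frac1{\bar s(V)}-\frac1V,
\]
and write $s_j=\bar s(V_j)\le1$ and $\kappa_j=\kappa(V_j)=O(1)$. Note that
$\kappa(\infty)=1$ and
\begin{equation}\label{eq:kLip}
|\kappa(V)-\kappa(V')|\le C\,|1/V-1/V'|\qquad\text{for }V,V'\in[1,\infty].
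\end{equation}

Call a weight {\em admissible} if it has the form $w=\phi(\ba^TA\ba/n)$, where
$A$ and $\phi:\R\to[0,1]$ are $M'$-measurable, and both $\|A\|$ and the
Lipschitz constant of $\phi$ are $O(1)$.

\begin{lemma}\label{lem:cav}
Uniformly over admissible $w$ and $M'$-measurable $\bu$ with $|\bu|=O(1)$,
\begin{equation}\label{eq:cav1}
\E_Q\big[w\la\bu,\ba\ra(g_j+\kappa_jx_j)\big]
=\E_Q\big[w\la\bu,(M')^{-1/2}\be_j\ra\big]+o(1).
\end{equation}
Further, $\E_Q[wx_j^2]=\E_Q[ws_j]+o(1)$, and
\begin{equation}\label{eq:cav2}
\E_Q[wx_jg_j]=\E_Q[wx_j^2/V_j]+o(1)=\E_Q[ws_j/V_j]+o(1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:U} and \eqref{eq:pure}, $w=w^\circ+o_Q(1)$ for
$w^\circ=\phi(\tr U^TAU\Sigma(\ba^\circ))$. The $L^4$ bounds allow us to
replace $w$ by $w^\circ$, and $\tau'$ by $t$ in \eqref{eq:dens}, in $g_j$ and
in $\la\bn,\ba\ra$. Write each expectation under $Q_0$ using \eqref{eq:dens},
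and condition on $M'$. Then $w^\circ$, $V_j$, $s_j$ and $\kappa_j$ are bounded
functions of $\ba^\circ$ that are constant on cells. Integrating over $x_j$
produces functions of $\eta$ of the form
\[
\int e^{-(\xi-\eta)^2/(2\sigma^2)}\pi(\xi,\xi-\eta)\,P(d\xi),
\]
with $\pi$ a monomial of degree at most two. Their Fourier transforms have
Gaussian decay, so \eqref{eq:cltPsi} applies.

By the first line of \eqref{eq:cltPsi} we may compute as if $\eta\sim N(0,v)$
under $Q_0$, given the cell and $\theta$. Write $V=V_j=\sigma^2+v$. After the
tilt \eqref{eq:dens}, $x_j$ has law proportional to $e^{-\xi^2/(2V)}P(d\xi)$,
whose second moment is $s_j$. Given $x_j$, the variable $g_j$ is
$N(x_j/V,\sigma^{-2}-V^{-1})$. This proves \eqref{eq:cav2} and the formula for
$\E_Q[wx_j^2]$. It also shows that $g_j(g_j+\kappa_jx_j)$ has mean
\[
\frac1{\sigma^2}+\frac1V\Big(\frac{s_j}V-1+\kappa_js_j\Big)=\frac1{\sigma^2}.
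\]
In view of \eqref{eq:U}, this is \eqref{eq:cav1} for $\bu$ parallel to $\bn$.

For $\bu=U\bu^\circ$, the main term on the right of \eqref{eq:cav1} is zero,
and $\la\bu,\ba\ra=\la\bu^\circ,\ba^\circ\ra$. We use the second line of
\eqref{eq:cltPsi} with
\[
\Psi(\eta)=\int e^{-(\xi-\eta)^2/(2\sigma^2)}
\Big(\frac{\xi-\eta}{\sigma^2}+\kappa_j\xi\Big)P(d\xi),
\]
absorbing $\kappa_j$ into the weight. Up to a constant factor, $\Psi*\varphi_v$
is the same function with $V$ in place of $\sigma^2$. Its derivative at zero is
therefore proportional to $s_j/V-1+\kappa_js_j=0$.
\end{proof}

\subsection{A lower bound on the cavity variance}

In this subsection and the next we assume that for all large $n$,
\begin{equation}\label{eq:H}
\E_Q[1/\zeta(M')]\le e^{40pn}.
\end{equation}
This hypothesis is removed in Section \ref{sec:remove}. It implies that w.h.p.\
$\zeta(M')\ge e^{-41pn}$, in which case
\begin{equation}\label{eq:dom}
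q_{M'}(d\bx)\le e^{41pn}\,e^{-p|\ba|^2/2}\prod_jP(dx_j).
\end{equation}
In particular, w.h.p.
\begin{equation}\label{eq:84}
|\ba|^2\le84n,\qquad\tr\Sigma(\ba^\circ)\le85,\qquad\tr\Sigma(\bc)\le85 .
\end{equation}
The second bound uses \eqref{eq:pure}, and the third follows by exchanging the
indices $1$ and $j$.

\begin{lemma}\label{lem:crude}
For each $v_*$ there are $p_0,t_0>0$ such that, if $p\le p_0$, $t\le t_0$ and
\eqref{eq:H} holds, then $V_j\ge v_*$ w.h.p.
\end{lemma}

\begin{proof}
{\bf I.} {\em Lower tails of quadratic forms.} Let $0\preceq B\preceq I$ and
$\eps\in(0,1)$. For i.i.d.\ entries of law $P$ we claim that
\[
\P\big(\bx^TB\bx\le(1-\eps)\Tr B\big)\le Ce^{-c_\eps\Tr B}.
\]
Indeed, choose $T$ with $\E[\xi^2{\bf 1}_{\{|\xi|\le T\}}]\ge1-\eps/4$. By
Bernstein's inequality, the sum $\sum_iB_{ii}x_i^2{\bf 1}_{\{|x_i|\le T\}}$ is
at least $(1-\eps/2)\Tr B$ outside an event of the stated probability.
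Condition on all $|x_i|$, and on the signs of the coordinates with $|x_i|>T$.
Then $|B^{1/2}\bx|$ is a convex $T$-Lipschitz function of the remaining signs,
and its second moment is at least the above sum. The claim follows from
Talagrand's inequality.

Combining the claim with \eqref{eq:dom}, for any family of at most $\sqrt n$
such $M'$-measurable matrices $B$, w.h.p.\ all of them satisfy
\begin{equation}\label{eq:lowtail}
\bx^TB\bx\ge(1-\eps)\Tr B-C_\eps pn .
\end{equation}

\noindent{\bf II.} {\em The spectrum of $M$ comes close to zero.} Fix a small
$\rho>0$ and let $t\le t_0(\rho)$. Put $G=(M+\rho)^{-1}$, $G'=(M'+\rho)^{-1}$,
$m=\tr G$ and $m_2=\tr G^2$. Schur's formula reads
\[
\frac1{G_{11}}=M_{11}+\rho-\frac{\bx^TG'\bx}n,\qquad
(G^2)_{11}=G_{11}^2\Big(1+\frac{\bx^T(G')^2\bx}n\Big).
\]
Apply \eqref{eq:lowtail} to $\rho G'$ and $(\rho G')^2$, with $\eps=\rho^3/4$
and $p$ so small that $C_\eps p\le\rho^3/4$. By interlacing and
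exchangeability, w.h.p.\ all but $o(n)$ indices $i$ satisfy
\[
1/G_{ii}\le M_{ii}+2\rho-m,\qquad(G^2)_{ii}\ge G_{ii}^2(1+m_2-\rho).
\]
Average over these $i$, using Jensen's inequality and \eqref{eq:global}. The
first bound gives $m+1/m\le2+3\rho+o_Q(1)$, so $m^2\ge1-4\sqrt\rho$ w.h.p. The
second then gives $m_2\ge(1-4\sqrt\rho)(m_2+\frac12)-o_Q(1)$. For small $\rho$
we conclude that w.h.p.
\begin{equation}\label{eq:m2}
\tr H^2\ge\frac1{10\sqrt\rho},\qquad\text{where }H:=(M''+\rho)^{-1}.
\end{equation}

\noindent{\bf III.} {\em The covariances are non-degenerate.} For each cell,
let $\Pi$ be the spectral projection of $H^{-1/2}(\Sigma+I)H^{-1/2}$ on
$[0,\frac12)$. Let $r$ be its rank, and $A=H^{-1/2}\Pi H^{-1/2}$. Then
$\Tr A\Sigma\le r/2$ and $\|A\|=\|\Pi H^{-1}\Pi\|\le\frac12$. Moreover,
\[
(\ba^\circ)^TA\ba^\circ=(\bx^\circ)^TE\Pi E\,\bx^\circ,\qquad
E=(M''H)^{-1/2}\succeq I,
\]
and $E\Pi E$ dominates the projection on its range, which has rank $r$. By
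\eqref{eq:lowtail} and \eqref{eq:pure}, for the cell of $\ba^\circ$ we have
w.h.p.\ $\frac34r-Cpn\le\frac12r+o(n)$. That is, $r\le Cpn$. By symmetry the
same holds for the cell of $\bc$. Denote the two projections by $\Pi_1,\Pi_2$.
On every cell $\Sigma+I\succeq\frac12H^{1/2}(I-\Pi)H^{1/2}$, so w.h.p.
\[
\tr\big[(\Sigma(\ba^\circ)+I)(\Sigma(\bc)+I)\big]
\ge\frac14\|(I-\Pi_1)H(I-\Pi_2)\|_2^2\ge\frac14\tr H^2-\frac{Cp}{\rho^2}.
\]
By \eqref{eq:v}, \eqref{eq:84} and \eqref{eq:m2}, w.h.p.\
$v\ge(40\sqrt\rho)^{-1}-Cp\rho^{-2}-172$. Now choose $\rho$, and then $p_0$,
small enough.
\end{proof}

\subsection{The covariance of a row and the limiting spectrum}

Let $k(\cdot)$ be a $[\frac12,2]$-valued function of probability measures on
$[0,\infty)$ that is Lipschitz for the Kolmogorov distance. By interlacing, its
values at $\mu_M$, $\mu_{M'}$ and $\mu_{M''}$ differ by $O(1/n)$. Write
\[
k=k(\mu_{M'}),\qquad K=(p+kM')^{-1},\qquad\bar V=t/p+\tr K^2 .
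\]

\begin{lemma}\label{lem:tap}
Assume \eqref{eq:H}. Suppose that for some $\eps\le\sqrt p$ and all admissible
$w$,
\begin{equation}\label{eq:hyp}
\frac1n\sum_j\E_Q\big[w(\kappa_j-k)^2x_j^2\big]\le\eps^2\,\E_Qw+o(1).
\end{equation}
Then, for every symmetric $M'$-measurable $A$ with $\|A\|=O(1)$,
\begin{equation}\label{eq:tap}
\big|n^{-1}\ba^TA\ba-\tr AK\big|\le\frac\eps p\,\|A\|_2+o_Q(1).
\end{equation}
Moreover,
\begin{equation}\label{eq:Vclose}
|V_j-\bar V|\le24\,\eps\,p^{-3/2}+o_Q(1).
\end{equation}
\end{lemma}

\begin{proof}
Dividing $A$ by $\|A\|_2+\delta$, with $\delta>0$ arbitrary, it suffices to
prove \eqref{eq:tap} with $1$ in place of $\|A\|_2$ when $\|A\|_2\le1$. Let
$X=n^{-1}\ba^TA\ba-\tr AK$, $T=AK(M')^{1/2}$ and $\bu_j=T\be_j$. Since
$\|K(M')^{1/2}\|^2\le1/(2p)$, the $\bu_j$ are bounded and $\|T\|_2^2\le1/(2p)$.
The vector $(g_j+kx_j)_j$ equals $(M')^{-1/2}K^{-1}\ba$. Therefore
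\[
\sum_j\la\bu_j,\ba\ra(g_j+kx_j)=\ba^TA\ba,\qquad
\sum_j\la\bu_j,(M')^{-1/2}\be_j\ra=\Tr AK .
\]
Summing \eqref{eq:cav1} over $j$ yields, for admissible $w$,
\[
\E_Q[wX]=\frac1n\sum_j\E_Q\big[w(k-\kappa_j)x_j\la\bu_j,\ba\ra\big]+o(1).
\]
Lemma \ref{lem:cells}, applied to the law of $\ba$ given $M'$, shows that up to
an error tending to zero in $L^1$,
\[
\frac1n\sum_j\la\bu_j,\ba\ra^2=\frac1n\ba^TTT^T\ba\le\frac2p\|T\|_2^2\le\frac1{p^2}.
\]
By Cauchy--Schwarz and \eqref{eq:hyp}, $|\E_Q[wX]|\le(\eps/p)\E_Qw+o(1)$. The
admissible choices $w=\min(1,(\pm X-\eps/p)_+)$ now give \eqref{eq:tap}.

Taking $A=K$ and using \eqref{eq:84}, we get
$\|K\|_2^2\le84/p+p^{-1/2}\|K\|_2+o_Q(1)$. So $\|K\|_2\le10p^{-1/2}$ w.h.p.
Also, $\|\Sigma(\bc)\|_2^2\le\frac2p\tr\Sigma(\bc)\le170/p$ w.h.p.

Let $K''=(p+k(\mu_{M''})M'')^{-1}$. By \eqref{eq:U}, $U^TKU$ and $K''$ differ
by a bounded matrix of bounded rank plus a matrix of norm $O(1/n)$. Hence
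\eqref{eq:tap} with $A=UBU^T$ gives, for bounded $M'$-measurable $B$,
\begin{equation}\label{eq:tap2}
\big|n^{-1}(\ba^\circ)^TB\ba^\circ-\tr BK''\big|\le\frac\eps p\|B\|_2+o_Q(1).
\end{equation}
With $B=\Sigma(\bc)$, this and \eqref{eq:v} show that
\[
|v-\tr\Sigma(\bc)K''|\le14\eps p^{-3/2}+o_Q(1).
\]
By \eqref{eq:pure}, $\tr\Sigma(\bc)K''=n^{-1}\bc^TK''\bc+o_Q(1)$. Finally,
apply \eqref{eq:tap2} with $B=K''$ and the indices $1$ and $j$ exchanged. This
gives $|n^{-1}\bc^TK''\bc-\tr K^2|\le10\eps p^{-3/2}+o_Q(1)$, and
\eqref{eq:Vclose} follows.
\end{proof}

For a probability measure $\mu$ on $[0,\infty)$ and $\rho>0$, let
$m(\rho)=\int(x+\rho)^{-1}\mu(dx)$. Set $c_0=10^{-3}$.

\begin{proposition}\label{prop:limit}
There are $p_0,t_0>0$ such that the following holds if $p\le p_0$, $t\le t_0$
and \eqref{eq:H} is satisfied. The laws of $(\mu_M,M_{11})$ are tight. For any
limit $(\mu,b)$ in law, almost surely $\int x\,d\mu\le3$, $b\le3$, and there is
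$V\in[c_0/p,\,p^{-1}+p^{-2}]$ with $\kappa=\kappa(V)\in[\frac12,2]$ such that
\begin{gather}
\rho\,m(\rho)^2-\big[\kappa\rho^2+(\kappa b-p)\rho-pt\big]m(\rho)+\kappa\rho-p=0
\quad\text{for all }\rho>0,\label{eq:quad}\\
p(b-t)=\bar s(V)/V.\label{eq:sum}
\end{gather}
Further, $\zeta(M)\ge e^{-25pn}$ w.h.p.
\end{proposition}

\begin{proof}
Take $v_*\ge1$ so large that $\bar s\ge\frac12$ and $\kappa\in[\frac12,2]$ on
$[v_*,\infty)$. It is increased once more in Step {\bf I}. Take $p_0,t_0$ as in
Lemma \ref{lem:crude}, with $p_0\le c_0/v_*$, and with $t_0$ so small that
$\tr M\le3$ w.h.p. This gives tightness.

\noindent{\bf I.} {\em $V_j\ge c_0/p$ w.h.p.} Since $\sum_jx_jg_j=p|\ba|^2$, it
follows from \eqref{eq:cav2} and \eqref{eq:84} that for admissible $w$,
\begin{equation}\label{eq:sumrule}
\frac1n\sum_j\E_Q[wx_j^2/V_j]=\frac1n\sum_j\E_Q[ws_j/V_j]+o(1)\le84p\,\E_Qw+o(1).
\end{equation}
By \eqref{eq:kLip} and Lemma \ref{lem:crude}, $(\kappa_j-1)^2\le C/(v_*V_j)$
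w.h.p. So \eqref{eq:hyp} holds with $k\equiv1$ and $\eps^2=Cp/v_*$. For $v_*$
large, \eqref{eq:Vclose} yields $|V_j-\bar V|\le1/(800p)+o_Q(1)$. On the
$M'$-measurable event $\{\bar V\le1/(400p)\}$ we then have $s_j/V_j\ge133p$
w.h.p. Taking its indicator as $w$ in \eqref{eq:sumrule} shows that this event
has probability $o(1)$. The claim follows.

\noindent{\bf II.} {\em Contraction.} Define $k_0\equiv1$ and
\[
\bar V_l(\mu)=\frac tp+\int\frac{\mu(dx)}{(p+k_l(\mu)x)^2},\qquad
k_{l+1}(\mu)=\kappa\Big(\bar V_l(\mu)\vee\frac{c_0}p\Big).
\]
Each $k_l$ is weakly continuous, and Lipschitz for the Kolmogorov distance. We
claim that for each $l$, w.h.p.
\begin{equation}\label{eq:iter}
|\kappa_j-k_l(\mu_{M'})|\le\eps_l:=2^{-l}\sqrt p .
\end{equation}
For $l=0$ and small $p_0$ this follows from Step {\bf I} and \eqref{eq:kLip}.
Suppose it holds for $l$. As $\E_Q[wx_j^2]\le\E_Qw+o(1)$, we have
\eqref{eq:hyp} with $k=k_l$ and $\eps=\eps_l$. Then \eqref{eq:Vclose},
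Step {\bf I} and \eqref{eq:kLip} give
\[
|\kappa_j-k_{l+1}|\le C\,\frac{p^2}{c_0^2}\,24\,\eps_l\,p^{-3/2}+o_Q(1)
\le C'\sqrt p\;\eps_l+o_Q(1).
\]
This proves \eqref{eq:iter} for $l+1$, provided $C'\sqrt{p_0}<\frac12$.

\noindent{\bf III.} {\em Passing to the limit.} Consider a joint limit
$(\mu,b,V)$ in law of $(\mu_M,M_{11},V_2)$, and put $\kappa=\kappa(V)$. By
\eqref{eq:iter}, $\kappa=\lim_lk_l(\mu)$ is a function of $\mu$. Use
Lemma \ref{lem:tap} with $k=k_l$, and let $l\to\infty$ after $n\to\infty$. From
\eqref{eq:Vclose}, and from \eqref{eq:schur} and \eqref{eq:tap} with $A=I$,
\begin{equation}\label{eq:bV}
V=\frac tp+\int\frac{\mu(dx)}{(p+\kappa x)^2},\qquad
b=t+\int\frac{\mu(dx)}{p+\kappa x}.
\end{equation}
Next take $A=M'(M'+\rho)^{-1}$ in \eqref{eq:tap}. By Schur's formula, the
$(1,1)$ entry of $(M+\rho)^{-1}$ converges, jointly with $\mu_M$, to the
reciprocal of
\[
b+\rho-\int\frac{x\,\mu(dx)}{(x+\rho)(p+\kappa x)} .
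\]
Both this expression and $b$ are functions of $\mu$. By exchangeability they
give the limits for all but $o(n)$ diagonal entries of $(M+\rho)^{-1}$ and of
$M$. Hence $b\le3$, and
\begin{equation}\label{eq:SD}
\frac1{m(\rho)}=b+\rho-\int\frac{x\,\mu(dx)}{(x+\rho)(p+\kappa x)} .
\end{equation}
For $\rho\ne p/\kappa$, the integral equals
$(\rho m(\rho)-p(b-t))/(\kappa\rho-p)$, which gives \eqref{eq:quad}. For
$\rho=p/\kappa$, by \eqref{eq:bV} it equals $b-pV$, while
$m(\rho)=\kappa(b-t)$. Then \eqref{eq:SD} reads $p(b-t)(1+\kappa V)=1$. This is
\eqref{eq:sum}, because $1+\kappa V=V/\bar s(V)$.

\noindent{\bf IV.} {\em The bound on $\zeta(M)$.} From \eqref{eq:quad},
$\rho m^2\le\kappa\rho(\rho+b)m+p$. Hence $m(\rho)\le2(\rho+3)+\sqrt{p/\rho}$,
and $\int_0^{2p}m(\rho)\,d\rho\le16p$ for small $p$. Now
\[
\tr\log(I+2pM^{-1})=\int_0^{2p}\tr(M+\rho)^{-1}\,d\rho,
\]
and by \eqref{eq:trG} the part $\rho\le\delta$ of this integral has mean at
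most $\delta/t$. So the left side is at most $16p+o_Q(1)$.
Lemma \ref{lem:pos} completes the proof.
\end{proof}

\subsection{The diagonal of the tilted ensemble}\label{sec:remove}

Let $u_p$ denote the small solution of $p(u)=p$, and write $b_p=b(u_p)$.

\begin{proposition}\label{prop:diag}
For $p_0$ small enough and all $p\le p_0/2$,
\[
\lim_{t\downarrow0}\limsup_{n\to\infty}\E_{Q_{n,p,t}}|M_{11}-b_p|=0 .
\]
\end{proposition}

\begin{proof}
{\bf I.} {\em The hypothesis \eqref{eq:H} holds for $p\le p_0/2$, $t\le t_0/2$
and all large $n$.} For $\ell\le n$, let $Z^{[\ell]}$ and $Q^{[\ell]}$ be
defined as $Z_n$ and $Q$, with the same $n,p,t$, but for the top left
$\ell$-by-$\ell$ corner of $M$. By \eqref{eq:schur},
\[
Z^{[\ell]}=Z^{[\ell-1]}\,\gamma_n\,r_\ell,\qquad
r_\ell:=\E_{Q^{[\ell-1]}}\zeta(M)\le1,
\]
where $\gamma_n=Z^{[1]}=\int_0^\infty\tau^{ptn/2}e^{-pn\tau/2}d\tau\le1$. Under
$Q^{[\ell]}$ the minor $M'$ has density $\zeta/r_\ell$ with respect to
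$Q^{[\ell-1]}$. Therefore $\E_{Q^{[\ell]}}[1/\zeta(M')]=1/r_\ell$.

By \eqref{eq:global}, $\prod_{\ell=2}^nr_\ell\ge e^{-2pn^2}$. So some
$\ell\in[n/2,n]$ satisfies
\begin{equation}\label{eq:ind}
r_\ell\ge e^{-26pn}.
\end{equation}
Under $Q^{[\ell]}$, the matrix $\sqrt{n/\ell}\,M$ has the law $Q_{\ell,p',t'}$
with $(p',t')=\sqrt{n/\ell}\,(p,t)$, and $\zeta$ is unchanged by this
rescaling. As $pn/\sqrt2\le p'\ell\le pn$, the bound \eqref{eq:ind} implies
\eqref{eq:H} for $Q_{\ell,p',t'}$. Proposition \ref{prop:limit} then gives
$r_{\ell+1}\ge\frac12e^{-25pn}\ge e^{-26pn}$ for large $n$. This is uniform in
$\ell\in[n/2,n)$, since that proposition applies along any convergent sequence
of parameters. By induction \eqref{eq:ind} holds for $\ell=n$, which implies
\eqref{eq:H}.

\noindent{\bf II.} {\em The equations at $t=0$.} The triples $(\mu,b,V)$ of
Proposition \ref{prop:limit} range over a compact set that does not depend on
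$t$, and $M_{11}$ is uniformly integrable. It thus suffices to show that any
such triple solving \eqref{eq:quad} and \eqref{eq:sum} with $t=0$ has $b=b_p$.

Put $\beta=\kappa b-p$ and $y(\rho)=\kappa\rho+\beta-2m(\rho)$. Then
\eqref{eq:quad} becomes
\[
\rho\,y(\rho)^2=\rho(\kappa\rho+\beta)^2-4\kappa\rho+4p .
\]
The function $y$ is analytic and increasing on $(0,\infty)$, and tends to
$+\infty$ at infinity. As $\rho\downarrow0$ we have $y^2\to\infty$, so
$y\to-\infty$. Hence $y$ vanishes at some $\rho_*>0$, which is a double root of
the cubic on the right. That cubic is therefore
$\kappa^2(\rho-\rho_*)^2(\rho+4r)$ for some $r$. Comparing coefficients,
\[
p=r\kappa^2\rho_*^2,\qquad\beta=\kappa(2r-\rho_*),\qquad\kappa r(r+\rho_*)=1 .
\]
Thus $r>0$, and $u:=\kappa r\rho_*/2$ lies in $(0,\frac12)$. In terms of $u$
and $r$,
\[
\kappa r^2=1-2u,\qquad p=4u^2/r,\qquad b=2r(1-u).
\]
Let $\alpha=1/(2V)\le p/(2c_0)$. By \eqref{eq:sum},
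$\alpha s(\alpha)=pb/2=4u^2(1-u)$. For $p_0$ small, both $\alpha$ and $u$ are
small, so $\alpha=\alpha_u$. Further,
\[
\kappa s_u=1-s_u/V=1-8u^2(1-u)=(1-2u)\Delta_u,
\]
so $r^2=s_u/\Delta_u$. This says that $p=p(u)$ and $b=b(u)$, as required.
\end{proof}

\subsection{LDP below the edge: proofs of Theorem \ref{thm:main} and Corollary
\ref{cor:F}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $b_0:=b_{p_0/2}$. We first compute $Z_n$. Differentiating,
\[
\frac\partial{\partial p}\,\frac1{n^2}\log Z_n(p,t)
=-\frac12\E_QM_{11}+\frac t2\,\E_Q\tr\log M .
\]
By Jensen's inequality and \eqref{eq:trG},
$\log t\le\E_Q\tr\log M\le\log\E_QM_{11}$. So the last term is negligible as
$t\downarrow0$. Integrate over $[p_1,p]$, using Proposition \ref{prop:diag} and
bounded convergence. By \eqref{eq:global}, the value at $p_1$ lies in
$[-2p_1,0]$, and we let $p_1\downarrow0$. Proposition \ref{prop:rf} gives
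$\frac12\int_0^pb_{p'}\,dp'=\frac p2b_p+I(b_p)$. We arrive at
\begin{equation}\label{eq:free}
\lim_{t\downarrow0}\limsup_{n\to\infty}
\Big|\frac1{n^2}\log Z_n(p,t)+\frac p2b_p+I(b_p)\Big|=0,\qquad0<p\le p_0/2 .
\end{equation}

Fix $b\in(b_0,2)$. For the upper bound, choose $p$ with $b_p=b$, and insert
\eqref{eq:free} in \eqref{eq:Zlow}. Letting $t\downarrow0$ and then
$\eps\downarrow0$,
\[
\limsup_{n\to\infty}\frac1{n^2}\log\P(\SDP(W)\le b)\le-I(b).
\]

For the lower bound, take $b'=b_p\in(b_0,b)$, and $\eps>0$ so small that
$\eps<b'$ and $b'+\eps\le b\sqrt{1-\eps}$. Let $\ell=\lceil(1-\eps)n\rceil$. By
Proposition \ref{prop:diag} and Markov's inequality, for small $t$ and large
$n$, with $Q$-probability at least $\frac12$ there are $\ell$ diagonal entries
of $M$ in $[b'-\eps,b'+\eps]$. On this event
$\tr M\ge b'':=(1-\eps)(b'-\eps)$. Also, since $M\succ0$, the corresponding
principal minor of $W$ has its top eigenvalue at most $b'+\eps$.

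Under $\P$, each $\ell$-by-$\ell$ principal minor of $W$ has the law of
$\sqrt{\ell/n}\,W_\ell$, where $W_\ell$ is our Wigner matrix in dimension
$\ell$. A union bound over the minors and \eqref{eq:Zup} give
\[
\frac12Z_n(p,t)\le2^n\,\P(\lambda_1(W_\ell)\le b)\,
\exp\Big(-\frac{pn^2}2(1-t)b''+b''n\Big).
\]
Every large $\ell$ arises from some $n$. Apply \eqref{eq:free}, and let
$t\downarrow0$, then $\eps\downarrow0$, and then $b'\uparrow b$. This yields
\[
\liminf_{\ell\to\infty}\frac1{\ell^2}\log\P(\lambda_1(W_\ell)\le b)\ge-I(b).
\]
Since $\SDP(W)\le\lambda_1(W)$, the two bounds prove the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:F}]
We have
$\frac12\lambda_1(W)\le F_n^{W,\bh}\le\frac12\lambda_1(W)+|\bh|$. For each
$\eps>0$, the event $\{|\bh|\le\eps\}$ is independent of $W$ and has
probability at least $e^{-O(n)}$. Theorem \ref{thm:main} and the continuity of
$I$ thus give the limit for $\P(F_n^{W,\bh}\le m)$. As $I$ is strictly
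decreasing, for small $\delta$ the event $\{|F_n^{W,\bh}-m|<\delta\}$ has rate
$I(2m+2\delta)$, and the remaining limit follows.
\end{proof}

\end{document}
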